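\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{mathptmx,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\de}{\partial}
\newcommand{\s}{\sigma}
\newcommand{\Int}{\operatorname{int}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{scholium}[lemma]{Scholium}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{A Gap in the Geometry of Wild Involutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Freedman and Starbird showed that Bing's wild involution of $S^3$ has a nearly exponential modulus of continuity in every coordinate system. Their Gap Conjecture predicts that exponential stretching is forced by wildness alone. We prove this for all involutions of $S^3$, of either orientation, with a square root in the exponent. If an involution is not topologically conjugate to a smooth one, then for some $c>0$ and \emph{every} small $\epsilon$, the $\delta$ in the definition of continuity satisfies $\delta^{-1}\geq e^{c\sqrt{\epsilon^{-1}}}$. In the Freedman--Starbird ordering of growth classes, no wild involution lies below the exponential class. In particular, H\"older and quasi-conformal involutions of $S^3$ are conjugate to orthogonal maps. The proof assumes nothing about how the involution was built.
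\end{abstract}

\maketitle

\section{Introduction}

An involution of $S^3$ is \emph{wild} if no topological change of coordinates makes it smooth. Bing's example \cite{bing52} fixes a horned sphere, and that of Montgomery and Zippin \cite{mz} fixes a wild knot. Both come from shrinking a decomposition, and the known shrinks distort distance enormously. Does every wild involution do so?

Following Freedman and Starbird \cite{fs}, let $\delta(\epsilon)$ be the supremum of those $\delta$ for which $\operatorname{dist}(x,y)<\delta$ implies $\operatorname{dist}(Jx,Jy)<\epsilon$. The \emph{modulus of continuity} of $J$ is $\delta^{-1}$, regarded as a function of $\epsilon^{-1}$. It grows polynomially when $J$ is H\"older. The theorem of \cite{fs} is that for each conjugate of Bing's involution it is exponential, up to logarithmic factors in the exponent, along some sequence of scales. The proof follows Bing's tree of solid tori. The Gap Conjecture of \cite{fs} asserts an exponential lower bound for all wild finite group actions in dimension three, where no such tree is available.

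We prove the following.

\begin{thm}\label{main}
Let $J$ be any wild involution of $S^3$. There is $c>0$ such that
\[
\delta^{-1}(\epsilon^{-1})\;\geq\; e^{c\sqrt{\epsilon^{-1}}}
\]
for all sufficiently small $\epsilon$.
\end{thm}

Growth functions are compared in \cite[\S3]{fs} up to replacing the argument by a power of itself. In that sense our bound is exponential, like the modulus of Bing's example. We do not obtain the conjecture exactly as stated: there is a square root, and we do not treat odd periods. For Bing's example, \cite{fs} gives a better rate along its sequence of scales.

\subsection*{Proof strategy for Theorem \ref{main}}
Wildness first yields a disk $D$, disjoint from $J(\de D)$, whose boundary cannot be contracted nearby without meeting the fixed set. As in Bing's parallel plane method, take $n\approx\epsilon^{-1}$ parallel copies of $D$. Color them red, and color their images blue. Red and blue disks meet in circles. As in \cite{fs}, a circle that encloses a fixed point and is far from it must enclose area at least $\delta^2$. So if we travel inward on a disk, taking the smallest branch at each fork, we come near the fixed set after $L\approx\log\delta^{-1}$ forks.

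The difficulty is that between forks we may cross many disks of the other color, by sliding along a long tube. This is what happens in Bing's shrinks. We construct a \emph{height} which is about $n$ somewhere on the rims of the disks, is bounded at the fixed set, and is conserved by tubes: what one color loses in a tube, the other gains. A weighted count then shows $n\leq CL^2$.

The height is built on a product of two trees, an idea borrowed from Guirardel \cite{guirardel}, using Dunwoody's tracks \cite{tracks}. The tracks perform a combinatorial version of the classical exchange of disks along circles of intersection.

\subsection*{A note on the quasi-conformal category}
Quasi-conformal maps are H\"older \cite{gehring}, so Theorem \ref{main} and (B) below give:

\begin{cor}\label{holder}
Every H\"older involution of $S^3$, and so every bi-Lipschitz or quasi-conformal one, is topologically conjugate to an orthogonal map.
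\end{cor}

The quasi-conformal question goes back to Heinonen and Semmes \cite[Question 26]{hs}; see the survey \cite{dpt}. Hamilton \cite{hamilton} announced that quasi-conformal reflections are tame. Grillet \cite{grillet} smoothed periodic maps whose Lipschitz constant is very close to $1$. In the other direction, Onninen and Pankka \cite{op} constructed wild involutions with Sobolev regularity.

\subsection{Tameness}
Besides the loop theorem we use the following results. Let $J$ be an involution of $S^3$ with fixed set $K$.
\begin{enumerate}
\item[(A)] $K$ is empty or a circle if $J$ preserves orientation, and is two points or a $2$-sphere otherwise \cite{smith}.
\item[(B)] If $K$ is tame then $J$ is conjugate to a PL involution \cite{moise80}. PL and smooth involutions are conjugate to orthogonal ones \cite{liv60,liv63,rub,wald}.
\item[(C)] Let $K$ be a circle or a $2$-sphere. Suppose that every neighborhood $V$ of a point of $K$ contains a neighborhood $V'$ of that point such that each loop in $V'\setminus K$ which is null-homologous in $S^3\setminus K$ contracts in $V\setminus K$. Then $K$ is tame. This is Bing's $1$-ULC criterion for spheres \cite{bing61}, and follows from Cannon's $1$-ALG criterion for circles \cite{cannon}.
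\item[(D)] $J$ is a uniform limit of smooth involutions. These may be taken to equal $J$ near any closed invariant set near which $J$ is smooth \cite[Theorem 1.1]{pardon}.
\item[(E)] If a smooth involution preserves a compact codimension zero submanifold of $S^3$, then $\pi_2$ of that submanifold is generated, as a $\pi_1$-module, by an invariant family of disjoint embedded spheres \cite{msy,dunwoody}.
\end{enumerate}

\section{Proof of Theorem}

\subsection{Preliminary notation}
Let $J$ be wild. By (A) and (B), its fixed set $K$ is a wild circle or $2$-sphere. The letter $\s$ denotes a smooth involution and $K_\s$ its fixed set. A loop is \emph{unlinked} if it is null-homologous in $S^3\setminus K_\s$. The letter $C$ denotes absolute constants, which may change from line to line.

\begin{lemma}[Ball Lemma]\label{ball}
For each $r>0$ there is $r'>0$ such that the following holds for all $\s$ close enough to $J$. The set $K_\s$ is a sphere of the same dimension as $K$. The $r'$-ball about any point of $K$ lies inside a smooth $\s$-invariant ball $B$ of diameter less than $r$. The ball $B$ meets $K_\s$, and unlinked loops in $\Int B\setminus K_\s$ contract there.
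\end{lemma}

\begin{proof}
Choose small concentric round balls $B_1\subset B_2\subset B_3$ about the point, with radii independent of the point, so that $\s B_1$ meets $B_1$ and $\s B_i\subset\Int B_{i+1}$ for $\s$ close to $J$. The sphere $\de B_2$ separates the connected invariant sets $P=B_1\cup\s B_1$ and $Q=S^3\setminus(B_3\cap\s B_3)$. By (E), they are separated by a sphere which is equal to or disjoint from its image. Let $B$ be the side containing $P$. Both $B$ and $\s B$ contain $P$ and miss $Q$, so they are nested, and hence equal.

Each such ball contains a fixed point, so $K_\s$ has more than two points and (A) determines its dimension. If $K_\s$ is a circle, it is unknotted by (B) and meets $\de B$ twice. So $B\cap K_\s$ is an unknotted arc. If $K_\s$ is a sphere, use $\s$ to fold a null-homotopy onto one side, and push it off $K_\s$.
\end{proof}

Call a smooth disk $D$ \emph{free} if $D\cap J(\de D)=\varnothing$.

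\begin{lemma}[Free Disk Lemma]\label{free}
There are a free disk $D$ and an open set $O\supset D\cup JD$ such that $\de D$ does not contract in $O\setminus K$.
\end{lemma}

\begin{proof}
Suppose not. Tame disks can be approximated by smooth ones, so this supposition is invariant under conjugation. Smoothing the manifold $(S^3\setminus K)/J$ and using Moise's approximation theorem \cite{moise52}, we may assume $J$ is smooth off $K$. We verify (C), which is a contradiction.

Fix a retraction $\rho$ of a neighborhood of $K$ onto $K$. Let $r$ be small. Let $\gamma$ be a loop in the $r'$-ball about a point of $K$ which bounds a $2$-chain missing $K$. Choose a $J$-invariant open neighborhood $N_0$ of $K$, in the domain of $\rho$, missing $\gamma$ and this chain.

If $N_1\subset N_0$ is a thin enough compact smooth invariant neighborhood of $K$, then for all $\s$ close to $J$:
\begin{equation}\label{dagger}
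\text{an unlinked loop $\beta$ in $N_1\setminus K_\s$ with $\rho\beta$ null-homotopic contracts in $N_0\setminus K_\s$.}
\end{equation}
Indeed, $\beta$ bounds a singular disk very near $K$, and so very near $K_\s$. If $K_\s$ is a sphere, fold the disk onto one side. If it is a circle, triangulate the disk finely with $1$-skeleton off $K_\s$. The linking numbers of the boundaries of the triangles sum to zero. Splicing small loops around $K_\s$ into interior edges makes them all zero, and Lemma \ref{ball} then fills the triangles inside $N_0\setminus K_\s$.

Compress $\de N_1/J$ in $(N_0\setminus K)/J$ as long as possible. This turns $N_1$ into an invariant compact neighborhood $N_2\subset N_0$ of $K$ whose boundary $\Sigma$ is $\pi_1$-injective in $N_0\setminus K$. Every loop in $\Sigma$ is homotopic in $\Sigma$ to one in $\de N_1$. By (D), choose $\s$ close to $J$ and equal to $J$ outside $\Int N_2$.

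The surface $\Sigma$ is also $\pi_1$-injective in $N_0\setminus K_\s$. Otherwise the loop theorem in $(N_0\setminus K_\s)/\s$ gives a compressing disk for $\Sigma$ disjoint from its $\s$-image. Since $\s=J$ on $\Sigma$, this disk is free. Its boundary would then contract in $N_0\setminus K$, which it does not.

Now let $B$ be the ball of Lemma \ref{ball} containing $\gamma$. Contract $\gamma$ in $\Int B\setminus K_\s$, transversely to $\Sigma$, and consider the outermost loops of intersection. They express $\gamma$, in $\Int B\setminus K$, as a product of conjugates of unlinked loops $\beta\subset\Sigma\cap\Int B$. Since $\rho$ is defined on $B$, each $\beta$ contracts in $N_0\setminus K_\s$ by \eqref{dagger}, and hence in $\Sigma$.

For a compact connected subsurface of $\Sigma/J$, the kernel of the map on $\pi_1$ is normally generated by the boundary curves that bound disks in $\Sigma/J$. So each $\beta$ is a product of conjugates, in $\Sigma\cap\Int B$, of simple curves $\alpha$ such that $\alpha$ and $J\alpha$ bound disjoint disks in $\Sigma$. Then $\alpha\cup J\alpha$ is an unlink in $\Int B$, so $\alpha$ bounds a free disk in $\Int B$. Thus each $\alpha$, and therefore $\gamma$, contracts in $(B\cup JB)\setminus K$. The diameter of this set tends to zero with $r$.
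\end{proof}

\subsection{Ladders}
Let $K_\s$ be a circle or a $2$-sphere. Let $\Gamma$ be an unknotted solid torus disjoint from $\s\Gamma$, and put $\Omega=S^3\setminus\Int(\Gamma\cup\s\Gamma)$.

\begin{defin}
A \emph{ladder} consists of $n+2$ disjoint proper disks in $\Omega$ bounded by parallel longitudes of $\Gamma$, the \emph{red walls}, and their $\s$-images, the \emph{blue walls}. Red and blue walls are required to be transverse.
\end{defin}

A \emph{circle} will mean a component of the intersection of two walls. It bounds a red disk $D(c)$ and a blue disk $D'(c)$. The circles cut the walls into compact \emph{pieces}, and the walls cut $\Omega$ into \emph{chambers}. The piece containing the boundary of a wall is its \emph{root}. Every definition and statement below also applies with the colors exchanged.

Given a compact set $Z$, call a set \emph{clean} if it misses $Z$. The \emph{size} of a disk is the largest number of disjoint subdisks which meet $Z$ and have clean boundary. The theorem will follow from this finite statement.

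\begin{prop}\label{ladder}
There is an absolute constant $C_0$ with the following property. Suppose a ladder lies in a $\s$-invariant open set $O$. Let $Z\subset\Omega$ be a compact connected $\s$-invariant set which contains $K_\s$ and meets each wall in finitely many components. Assume:
\begin{enumerate}
\item[(Z1)] each $z\in Z$ is joined to $\s z$ by a path in $Z$ made of five subpaths, each meeting at most one wall of each color;
\item[(Z2)] each wall has size at most $N$, where $N\geq2$.
\end{enumerate}
If $n\geq C_0\log^2N$, then the boundary of some red wall bounds a disk in $O\setminus Z$.
\end{prop}

Assume there is no such disk. We will show $n\leq C\log^2N$. Among the ladders in $O$ with the given boundary that satisfy the hypotheses, minimize first the number of components in which the red walls meet $Z$, and then the number of circles.

A \emph{band} is a clean piece which is an annulus between two circles. A \emph{column} is a maximal chain of clean circles joined by red bands. A \emph{row} is the same with blue bands. A \emph{tube} is a maximal set of clean circles connected by bands of either color.

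No clean circle is $\s$-invariant. If $K_\s$ is a sphere, this is because $\s$ exchanges its sides. If $K_\s$ is a circle, note that $\s$ would act freely on the clean circle $c$, preserving its orientation, while exchanging $D(c)$ and $D'(c)$. It would then reverse the orientation of $S^3$.

\begin{lemma}[Tightening Lemma]\label{tight}\leavevmode
\begin{enumerate}
\item[(a)] No piece is a clean disk. Hence every $D(c)$ meets $Z$.
\item[(b)] If a blue band $A$ joins $c$ to $c^+$, then $D(c)$ and $D(c^+)$ are disjoint. With $A$ they bound a ball $B(A)\subset S^3\setminus\Gamma$ whose interior misses the red walls. In particular, they leave $A$ on the same side.
\item[(c)] If blue bands leave two circles of a column on the same side, then blue bands leave all circles between them on that side. The other ends are consecutive circles of one column, in the same order.
\end{enumerate}
\end{lemma}

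\begin{proof}
We will replace a subdisk of a red wall, or an annulus between nested circles, by a clean surface with the same boundary, and change the blue wall symmetrically. This preserves (Z1) and (Z2). Suppose the new surface runs in one chamber, parallel to a union of pieces which has no piece in common with its $\s$-image. Then the new red and blue walls meet only in old circles. Where they merely touch we pull them apart, which can be done equivariantly since clean circles are not invariant.

(a) If a blue piece is a clean disk bounded by $c$, replace $D(c)$ by a parallel copy of it, taken on the side from which the rest of the red wall arrives. This removes $c$ and creates no circles.

(b) If $c^+\subset D(c)$, replace the red annulus between them by a copy of $A$ in the same way. Again $c$ disappears. So the two disks are disjoint, and with $A$ they form a sphere in the solid torus $S^3\setminus\Gamma$. The rest of the red walls is connected to $\Gamma$ and so lies outside the ball.

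(c) Let $A_i$ join $c_i$ to $c_i^+$, for $i=1,2$, with $c_2\subset D(c_1)$. The band $A_2$ lies in $B(A_1)$, and by (b) it cannot end in $D(c_1)$. So $c_2^+\subset D(c_1^+)$. Let $A_0$ be the red annulus from $c_1$ to $c_2$, and $A_3$ the one from $c_1^+$ to $c_2^+$. We may replace $A_3$ by a parallel copy of $A_1\cup A_0\cup A_2$, and restore general position away from $Z$. By minimality $A_3$ is clean, so by (a) it is a union of bands.

If $A_0$ is a single band, then so is $A_3$, since otherwise this replacement lowers the number of circles. Here $\s A_0\neq A_1$, because equality and $\s c_1\neq c_1$ would give $c_1^+=\s c_1=c_2$, contrary to (b). Likewise $\s A_0\neq A_2$.

In general, apply the single band case, with colors exchanged, to the red bands running inward from $c_1$ and $c_1^+$. It shows that the next circles of the two columns are joined by a blue band. Induction finishes the proof.
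\end{proof}

Give a tube local coordinates in $\Z^2$: moving inward across a blue band adds $1$ to $x$, and moving inward across a red band adds $1$ to $y$.

\begin{lemma}[Tube Lemma]\label{tube}
These coordinates identify each tube $R$ with a finite connected subset of $\Z^2$ whose rows and columns are intervals, adjacent points being joined by bands. Moreover $\s R\neq R$.
\end{lemma}

\begin{proof}
Let $\widetilde R$ be the smallest cover of $R$ on which $x$ and $y$ are single valued. By Lemma \ref{tight}(c), each column of $\widetilde R$ has at most one neighboring column on each side. So distinct columns have distinct $x$, and similarly for rows. Thus $\widetilde R$ is a subset of $\Z^2$ of the stated kind, perhaps infinite. Shortest paths in it are monotone staircases.

Suppose there is a nonzero deck translation. It gives a closed monotone staircase in $R$. The bands along a simple subloop form a clean torus $\mathbb T$, which crosses walls of both colors. By Lemma \ref{tight}(b), the red disks all leave $\mathbb T$ on its $+y$ side. An innermost one shows that $Z$, being connected, lies on that side. An outermost one shows that $\Gamma$ lies on the other side. Likewise $Z$ lies on the $+x$ side and $\s\Gamma$ on the other. So the staircase has negative slope, and $\mathbb T$ separates $Z$ from $\Gamma\cup\s\Gamma$.

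If $\s R=R$, then $\s$ lifts to a map $(x,y)\mapsto(y+a,x+b)$. Its square is the deck translation $(a+b,a+b)$, so $a+b=0$ by the previous paragraph. The function $x-y-a$ changes sign under the lift, so it vanishes at some point of $\widetilde R$. That point is an invariant clean circle, which is impossible. Hence $\s R\neq R$.

It follows that $\mathbb T$, if it existed, would be disjoint from $\s\mathbb T$. The sides of these tori containing $Z$ would be strictly nested and exchanged by $\s$, which is absurd. So $\widetilde R=R$.
\end{proof}

Let $X$ be the dual square complex. It has a vertex for each chamber, an edge for each piece, and a square for each circle. Each wall appears in $X$ as a tree made of midlines of squares. Let $\mu$ be the edge loop dual to a meridian of $\Gamma$, which consists of the red roots, and let $\mu'=\s\mu$. Since $\pi_1\Omega\to\pi_1X$ is onto, $\mu$ and $\mu'$ generate $H_1(X;\Z/2)$.

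By Lemma \ref{tube}, the squares of a tube $R$ form a disk whose interior $\Int R$ is open in $X$. (A chamber surrounded by four bands has no other faces, since the union of $\Gamma$, $\s\Gamma$ and the walls is connected.) The \emph{entry} of a column is the piece just outside its outermost circle, and its \emph{exit} is the piece just inside its innermost circle. The red edges of the boundary loop $\de R$ are the entries of the columns in order, followed by their exits in reverse order.

\subsection{Slots and light paths}
The red walls cut $S^3\setminus\Gamma$ into balls, one of which contains $\s\Gamma$. Give the two walls of that ball the \emph{label} $0$, and label the others $1,\dots,n$ in order. Label the blue walls symmetrically. For an edge path $p$ in $X$, list the labels of its red edges and, separately, those of its blue edges. Let $\ell(p)$ be the total number of maximal constant \emph{runs} in the two lists. As in Bing's count of transitions between planes, repeated crossings of one wall cost nothing.

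\begin{defin}
A \emph{bundle} is a maximal sequence of consecutive columns of a tube with the same label. The first and last are \emph{end bundles}, and the others are \emph{inner}. A \emph{slot} is an inner bundle with nonzero label. Rows give blue bundles and slots. The $2n$ walls with nonzero label are also counted as slots, the \emph{top slots}. A tube is \emph{wide} if it has inner bundles of both colors.
\end{defin}

Say that something lies \emph{inside} a column if it lies in the red disk bounded by the innermost circle and is not that circle. For a bundle $b$ and a slot $s$, write $b<s$ if some column of $b$ lies inside some column of $s$. A top slot is above everything on its wall.

\begin{lemma}[Nesting Lemma]\label{nest}
If $b<s$, then every column of $b$ lies inside some column of $s$. Hence $<$ is a strict partial order on slots.
\end{lemma}

\begin{proof}
Let $\kappa'\in b$ lie inside $\kappa\in s$, and let a band $A'$ join $\kappa'$ to a neighbor in $b$. Since $s$ is inner, a band $A$ leaves $\kappa$ on the same side, ending at some column $\kappa^+$. Then $A'$ lies in $B(A)$ and ends on one of its two red disks. By Lemma \ref{tight}(b) and (c) it does not end on $\kappa$ or $\kappa^+$ themselves. So it ends inside one of them, which has the label of $s$ and hence belongs to $s$. This proves the first claim and transitivity. A relation $s<s$ would give an infinite ascending chain of columns.
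\end{proof}

Put $L=\lceil\log_2N\rceil$. The circles of a column $\kappa$ bound red disks of a common size $a\in[1,N]$. Define the \emph{weight}
\[
w(\kappa)=2L-\lfloor\log_2a\rfloor\in[L,2L].
\]
In each slot $s$ choose a column $\kappa_s$ of greatest weight. Let $w(s)$ be its weight and $x_s$ its exit. For a top slot, use the size of the wall (or $1$ if that is zero), and let $x_s$ be the root. All choices are made $\s$-equivariantly, as Lemma \ref{tube} permits.

A clean exit is neither a disk nor a band, so at least two columns begin just inside it. The smallest has at most half the size, so its weight is greater by at least $1$. Call a slot $s$ \emph{active} if $x_s$ is clean. By (Z2) a wall has at most $N-1$ clean pieces that branch, so there are at most $2nN$ active slots.

\begin{defin}
The \emph{light path} of an active slot $s$ starts at $x_s$. It enters a smallest column just inside, passes to the exit of that column, and repeats. It stops when it enters a column belonging to a slot, where it \emph{arrives}, or when it reaches an exit that is not clean.
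\end{defin}

All columns that a light path passes through lie in end bundles. Also:
\begin{equation}\label{once}
\text{each bundle is entered by at most one light path.}
\end{equation}
Indeed, suppose the paths of $s$ and $s'$ enter $b$. By Lemma \ref{nest}, the column entered by the second path lies inside a column of $s$. The nearest slot above that column is $s'$, so $s'\leq s$. By symmetry $s=s'$.

For each slot $s$ in a tube, let $y_s$ be the entry of the column at which a light path arrives. If none arrives, take the entry of any column of $s$. Place $w(s)$ \emph{entry tokens} at $y_s$ and $w(s)$ \emph{exit tokens} at $x_s$.

\subsection{The height}
Let $X^*$ be $X$ with the interiors of the wide tubes removed. It contains every edge that is not a band. We evaluate a function of vertices on an edge by averaging over its ends.

\begin{lemma}[Height Lemma]\label{height}
There is a function $u\geq0$ on the vertices of $X^*$ such that:
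\begin{enumerate}
\item[(H1)] $u$ changes by at most $2\ell(p)$ along any edge path $p$ in $X^*$;
\item[(H2)] $u(v)\,u(\s v)=0$ for every vertex $v$;
\item[(H3)] $u(x_s)\geq n/4-C$ for some top slot $s$;
\item[(H4)] in every tube, some bijection from entry tokens to exit tokens changes $u$ by at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: two trees.} In the interior of each wide tube choose an arc, the \emph{slit}, crossing the red midline of each column of the inner bundles once and missing the other red midlines. The complement of the slits deformation retracts to $X^*$. Put $F=\pi_1X^*$.

The slits cut the red walls of $X$ into subtrees. If $s$ is a red top slot, or a red slot in a wide tube, its \emph{block} is the subtree that crosses $x_s$. Distinct slots have distinct blocks. The lifts of the blocks to the universal cover are disjoint two-sided trees. They are dual to a tree $T$, and $F$ acts freely on its edges. Subdivide each edge belonging to $s$ into $w(s)$ \emph{unit edges}. We have an equivariant map $\phi$ from the vertices of $\widetilde{X^*}$ to $T$. The blue walls give $T'$ and $\phi'$ symmetrically, for the same group $F$.

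\emph{Step 2: if all red edges of a path $p$ in $X^*$ have the same label $t$, then a lift of $p$ crosses at most one lifted block.} This is clear for $t=0$, so let $t\neq0$.

Suppose $p$ crosses the blocks of $s$ and $s'$. If $s$ is not a top slot, choose a band $A$ between each pair of consecutive columns, from the column before $s$ to the column after $s$. The frontier of the union of the balls $B(A)$ consists of bands of a wide tube and two disks with labels other than $t$. So $p$, drawn in $\Omega$, stays in this union, and all its red edges lie inside columns of $s$. These columns are slit, so none of them separates $x_{s'}$ from the rest of its block. Hence $s'\leq s$, which also holds if $s$ is a top slot. By symmetry $s=s'$.

It remains to see that only one lift of this block is crossed. The path lies in the part $X_t$ of $X$ between the two red walls next to wall $t$. This part is simply connected, because the corresponding region of $\Omega$ is a ball; here we use $t\neq0$. Where the first or last inner bundle of a wide tube has label $t$, prolong the slit to the next red midline. Now the slits meet $X_t$ in disjoint arcs, each with at least one end on the frontier of $X_t$. By van Kampen's theorem the components of their complement in $X_t$ are simply connected. One component contains both $p$ and the block, and it lifts homeomorphically. This proves the claim.

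\emph{Step 3: straightening the boundary of a wide tube $R$.} Follow $\phi$ along a lift of $\de R$, one red run at a time.
\begin{itemize}
\item The run around an end bundle returns $\phi$ to its starting value. Indeed, it can be pushed across $\Int R$, past the end of the slit, to miss all red walls. Runs with label $0$ do not move $\phi$.
\item The run of exits of a slot $s$ moves $\phi$ across $w(s)$ unit edges, at $x_s$.
\item The run of entries of $s$ crosses at most one lifted block, by Step 2. If that block belongs to $s'$, then a column of $s$ lies inside $\kappa_{s'}$, or $s'$ is the top slot of its wall. So $w(s')\leq w(s)$.
\end{itemize}
Alter $\phi$ along this loop so that it is constant on end bundles and makes the net move of each run of entries all at once, at $y_s$. Do the same for $\phi'$. We obtain an edge loop $\lambda_R$ in the square complex $(T\times T')/F$. It is homotopic to the image of $\de R$ under $(\phi,\phi')$, and by Step 2 it stays within $4L$ of that image.

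The unit edges that $\lambda_R$ traverses at $x_s$ will be called \emph{sources}. They represent the exit tokens of $s$. At $y_s$ it traverses at most $w(s)$ unit edges. We add \emph{dummy} marks there so that edges and marks together represent the $w(s)$ entry tokens.

Attach a disk along each $\lambda_R$, and call the resulting complex $W$. In each disk, join the entry tokens to the exit tokens by disjoint arcs. This is possible because they are equal in number: repeatedly pair two neighbors of opposite kinds. We do this equivariantly, so that $\s$ acts on $W$, exchanging the colors.

The map $F\to\pi_1W$ is onto and kills each $\de R$. So the images of $\mu$ and $\mu'$, which we denote by the same letters, generate $H_1(W;\Z/2)$. Their unit edges are also called sources.

\emph{Step 4: tracks.} Each $F$-orbit of unit edges of $T$ is represented by exactly one source. So for each unit edge $e$ of $T$ there is a unique vertex $r(e)$ of $T'$ such that $e\times r(e)$ projects to a source. Define $r(e')\in T$ for unit edges $e'$ of $T'$ in the same way.

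We assign \emph{parents} to edges of $W$. For an edge $e\times v$ with $v\neq r(e)$, let $e'$ be the first edge on the way from $v$ to $r(e)$. Of the two sides of the square $e\times e'$ parallel to $e'$, the parent is the one nearer $r(e')$. Edges of the other color are treated symmetrically. Join each edge to its parent by an arc. Every square then contains exactly two arcs, and they cut off opposite corners. The parent of a source on $\lambda_R$ is the edge joined to it in the attached disk. Sources joined to dummies, and those on $\mu$ and $\mu'$, have no parent.

A \emph{track} is a class of the equivalence relation generated by parenthood. Each edge has at most one parent, so a track contains at most one edge with no parent. Thus the successive unit edges of $\mu$ lie in distinct tracks $t_1,\dots,t_M$, where $M\geq nL$. None of these contains an edge of $\mu'$ or a source joined to a dummy. So around any $2$-cell the passages through $t_j$ are paired by arcs. Hence $t_j$ is a mod $2$ cocycle, with value $1$ on $\mu$ and $0$ on $\mu'$.

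\emph{Step 5: the function.} Let $m=\lfloor M/2\rfloor$. For $j\leq m$, the cocycle $t_j+t_{j+m}$ is the coboundary of a set $U_j$ of vertices, which we choose to miss $\mu'$. Put
\[
h=\sum_{j=1}^m 1_{U_j},\qquad u=\frac1L\,h\circ(\phi,\phi').
\]
The function $h$ changes by at most $1$ along each edge, so Step 2 gives (H1). The vertices of $\mu$ just before its first edge and just after its $m$th edge are separated by every $U_j$. One of them has $h\geq m/2$, which gives (H3).

The arcs in a $2$-cell are disjoint. So $1_{U_j}$ takes the same value at both ends of any arc not belonging to $t_j$ or $t_{j+m}$. This has two consequences.

First, $h$ changes by at most $C$ along each arc in an attached disk. This gives (H4) for wide tubes.

Second, $1_{U_j}$ is constant along each track $\s t_k$. The constant is zero, since that track meets $\mu'$. Likewise $\s U_k$ misses all edges of every $t_j$. So no edge leaves $U_j\cap\s U_k$. This set misses $\mu'$ and $W$ is connected, so it is empty. This is (H2).

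Finally, suppose a tube is not wide and has a slot $s$, say red. It has at most two blue bundles. A monotone staircase in the tube gives a path $p$ in $X^*$ from $y_s$ to $x_s$ with $\ell(p)\leq C$. So (H4) holds slot by slot, by (H1).
\end{proof}

\subsection{The endgame}
A slight perturbation of a path from (Z1) crosses only pieces that meet $Z$. It gives a path $p$ in $X^*$ from a vertex $v$ to $\s v$ with $\ell(p)\leq10$. By (H1) and (H2), there is an absolute constant $u_0$ such that $u\leq u_0$ on all pieces that are not clean.

Let $\Lambda$ be a large absolute constant, to be chosen last. The constants $C$ below do not depend on it. Put
\[
\eta=\frac1{\Lambda L},\qquad \psi=e^{\eta\max(u-u_0,\,0)}-1,\qquad \Phi(R)=\sum_{s\text{ a slot of }R}\psi(x_s).
\]
Note that $\psi$ vanishes on pieces that are not clean. A light path may lose much height while passing through an end bundle. The next lemma charges this loss to the slots of the same tube.

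\begin{lemma}[Toll Lemma]\label{toll}
For any tube $R$ and any edges $x,y$ of $\de R$,
\[
\psi(x)\geq(1-C\eta)\psi(y)-C\eta\,\Phi(R)-C.
\]
\end{lemma}

\begin{proof}
Put $\Psi=\psi+1$ and $k=\min(\ell(\de R),1/\eta)$. By (H1), $\Psi(y)-\Psi(x)\leq2\eta k\,\Psi(y)$. This suffices if $k\leq100$.

Otherwise follow $\de R$ from $y$ for $\lfloor k\rfloor$ runs. Discard the incomplete runs, those of end bundles, and those with label $0$. At least $k/4$ remain, and each carries at least $L$ tokens. By (H1) and (H4), at least $kL/8$ exit tokens have $u\geq u(y)-2k-C$, and hence $\Psi\geq\Psi(y)/C$. The sum of $\psi$ over all exit tokens is at most $2L\Phi(R)$. So $k\Psi(y)\leq C(\Phi(R)+k)$. Since $\eta k\leq1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ladder}]
Consider the light path of an active slot $s$. Let $R_1$ be the first tube it passes through, and skip ahead to the last column of $R_1$ it passes through. Continue in this way. We obtain distinct tubes $R_1,\dots,R_q$, each with a chosen column. Let $w_j$ be the weight of the $j$th column and $\psi_j$ the value of $\psi$ at its exit.

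Put $\psi_0=\psi(x_s)$. Put $w_0=w(s)$, unless $s$ is a top slot; a root need not branch, so in that case put $w_0=w(s)-1$. Then $w_j\geq w_{j-1}+1$, so $q\leq L+1$. For large $\Lambda$, Lemma \ref{toll} gives
\[
w_j\psi_j\geq\left(w_{j-1}+\tfrac12\right)\psi_{j-1}-\frac C\Lambda\Phi(R_j)-CL.
\]
If the path arrives at $s'$, put $E(s)=w(s')\psi(y_{s'})$, which is at least $(w_q+1)\psi_q$. Otherwise $q\geq1$ and $\psi_q=0$, and we put $E(s)=0$. In both cases
\begin{equation}\label{lower}
E(s)\geq\left(w_0+\tfrac12\right)\psi(x_s)-\frac C\Lambda\sum_{j=1}^q\Phi(R_j)-CL^2.
\end{equation}

Let $S=\sum\psi(x_s)$ and $V=\sum w(s)\psi(x_s)$, summed over all slots in tubes. Then $S=\sum_R\Phi(R)$ and $V\leq2LS$. A tube has at most four end bundles, so by \eqref{once} it occurs in \eqref{lower} for at most four slots. Inactive slots have $\psi(x_s)=0$. Summing over the at most $2nN$ active slots gives
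\[
\sum_sE(s)\geq\frac12\sum_{s\text{ top}}\psi(x_s)+V+\frac S2-\frac C\Lambda S-CnNL^2.
\]
On the other hand, by \eqref{once} the light paths arrive at distinct slots. So $\sum E(s)$ is the sum of $\psi$ over at most $4nNL$ distinct entry tokens. By (H4),
\[
\sum_sE(s)\leq e^{C\eta}V+CnNL\leq V+\frac C\Lambda S+CnNL.
\]
Now fix $\Lambda$ so large that $S/2$ absorbs both terms $CS/\Lambda$. We are left with
\[
\sum_{s\text{ top}}\psi(x_s)\leq CnNL^2.
\]
By (H3), $e^{\eta(n/4-C)}\leq CnNL^2$. So $n\leq C\Lambda L(L+\log n)$, and therefore $n$ is at most an absolute constant times $L^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $D$ and $O$ from Lemma \ref{free}. Thicken $D$ to a smoothly embedded $\mathbb D\times[0,1]\subset O$. Choose a thin solid torus $\Gamma$ meeting it exactly in $\de\mathbb D\times[0,1]$. If both are thin enough, they miss $J\Gamma$, and $J(\mathbb D\times[0,1])\subset O$. Scale the Euclidean disk $\mathbb D$ so that each level is parametrized by a $1$-Lipschitz map. Constants $c_i$ depend only on these choices.

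Let $\epsilon$ be small and put $d=\frac15\min(\epsilon,\delta(\epsilon))$. Cover $K$ by finitely many open $d$-balls centered on $K$. By (D), choose $\s$ within $d$ of $J$, so close that $K_\s$ lies in these balls and Lemma \ref{ball} and the conditions above hold for $\s$. Then $\s$ carries sets of diameter at most $4d$ to sets of diameter at most $2\epsilon$. Let $Z_0$ be the union of the closed balls and their $\s$-images. It is connected and invariant, and it lies in $\Omega$ when $\epsilon$ is small.

Choose $n+2\geq c_1/\epsilon$ levels at mutual distance at least $5\epsilon$. Move their interiors by less than $d$ to obtain a ladder in $O\cap\s O$. (If $K_\s$ is a sphere, first make the levels transverse to it and nowhere perpendicular, in an invariant metric.) Two things follow.
\begin{enumerate}
\item Each ball together with its image is connected and meets at most one wall of each color.
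\item A segment of length at most $d$ in the parameter disk of a red wall meets at most one blue wall.
\end{enumerate}
Call a circle \emph{thin} if its red or its blue disk has parameter area less than $d^2$. Suppose $D(c)$ has such small area, and let $z\in D(c)$. A segment of length less than $d$ joins $z$ to $c$. By (2), all circles that contain $z$ or separate it from $c$ lie on the blue wall of $c$.

Remove disk pieces missing $Z_0$, one at a time, as in Lemma \ref{tight}(a). This only deletes circles and points of intersection with $Z_0$. We keep the original meaning of thin, so the last observation remains true for $z\in Z_0$. Now every disk bounded by a circle meets $Z_0$.

Let $Z$ be the union of $Z_0$ with all pieces that meet $Z_0$ or have a thin boundary circle. It contains each disk of small area bounded by a thin circle. By the observation, each point of $Z$ is joined to $Z_0$ by two paths in $Z$, each meeting at most one wall of each color. With (1), this gives (Z1) and shows that $Z$ is connected.

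The set $Z$ meets each wall in a union of pieces and circles. If a component of this intersection misses the boundary of the wall, its outer boundary is a circle. That circle is not thin, or the piece outside it would belong to the component. So disjoint subdisks which meet $Z$ and have clean boundary contain unnested circles, each of which originally enclosed area at least $d^2$. Hence (Z2) holds with $N=\operatorname{area}(\mathbb D)/d^2$.

Since $K\subset Z$ and $\de D$ does not contract in $O\setminus K$, the conclusion of Proposition \ref{ladder} fails. So $n<C_0\log^2N$, and for small $\epsilon$ this gives $\log d^{-1}\geq c_2\epsilon^{-1/2}$. In particular $d=\delta(\epsilon)/5$ once $\epsilon$ is small, and the theorem follows.
\end{proof}

\section{Scholium and Conjectures}

The theorem also controls rotations of any even period.

\begin{scholium}
Let $g$ be an orientation preserving homeomorphism of $S^3$ of period $2m$ which fixes a simple closed curve pointwise. If $g$ is not conjugate to a rotation, then $g^m$ obeys the lower bound of Theorem \ref{main}. In particular, $g$ is not H\"older.
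\end{scholium}

\begin{proof}
A power of $g$ of prime order has a circle as its fixed set \cite{smith}. So every nontrivial power fixes exactly the given curve. If $g^m$ is not wild, the curve is tame. Then $g$ is conjugate to a PL map \cite{moise80}, and so to a rotation by the solution of the Smith conjecture \cite{mb}. Otherwise Theorem \ref{main} applies to $g^m$.
\end{proof}

For odd period, several translates of a wall must be uncrossed at once. They meet in triple points, and the circles on a wall no longer form a tree. We expect the conclusion to survive.

\begin{conj}
If a finite group action on a closed $3$-manifold is not conjugate to a smooth action, then some element obeys the lower bound of Theorem \ref{main}.
\end{conj}

\subsection*{Questions}
The square root comes from two separate factors of $\log N$. One arises because a fork raises a weight only by a factor of about $1+1/\log N$. The other arises from the number of active slots. Is $\log^2N$ the true order in Proposition \ref{ladder}? Our proof uses the continuity of $J$ at only one scale. Could an argument comparing many scales give a fully exponential bound, along some sequence of scales, for every wild involution?

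\end{document}
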